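\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{remark}{Remark}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}
\title{The Erd\H{o}s--Szemer\'edi sunflower conjecture via vanishing products in a group ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Naslund and Sawin \cite{NS} proved that, for large $N$, a family of subsets of an
$N$-element set without a sunflower with three petals has at most $1.89^N$ members.
The Erd\H{o}s--Szemer\'edi conjecture predicts a bound $(2-\varepsilon_r)^N$ for every
number $r$ of petals, and their argument gives nothing for $r\geqslant 4$. We prove the
conjecture for all $r$, with $\varepsilon_r$ of order $r^{-2}$, and lower the base for three
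petals to $1.851$. The proof uses Petrov's idea of large subspaces with zero product in a
group ring. We also find sunflowers with petals of prescribed prime power size, and we bound
the sets without $r$-sunflowers in $\{1,\dots,D\}^n$ by $(4D^{1-2/r})^n$.
\end{abstract}

Distinct sets $B_1,\dots,B_r$ form an \emph{$r$-sunflower} if all their pairwise intersections
are equal to the same set $K$, the \emph{kernel}. The sets $B_j\setminus K$ are the
\emph{petals}. Let $F_r(N)$ be the maximal size of a family of subsets of an $N$-element set
without $r$-sunflowers. For $r\geqslant 3$ denote
$$
\beta_r=\frac r2\left(\frac{r}{r-2}\right)^{(r-2)/2},\qquad
\kappa_r=1+\left(1-\frac1{\beta_r}\right)^{1/r}.
$$
Thus $\kappa_3=1.8504\dots$ and $\kappa_4=1.9306\dots$. The numbers $\beta_r$ increase with $r$
and satisfy $5/2<\beta_r<er/2$, whence $\kappa_3\leqslant \kappa_r<2-2/(er^2)$.

The Erd\H{o}s--Szemer\'edi conjecture, which goes back to \cite{ES}, says that
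$\limsup_N F_r(N)^{1/N}<2$ for every $r$; see also \cite{DEGKM,ASU}. It would follow from the
conjecture of Erd\H{o}s and Rado \cite{ER} that a family of $k$-element sets without
$r$-sunflowers has at most $C_r^k$ members. Alweiss, Lovett, Wu and Zhang \cite{ALWZ} came
close to the latter, and after \cite{R,BCW} their bound is $(Cr\log k)^k$. It yields
$F_r(N)\leqslant 2^{N-c_rN/\log N}$, which is the best earlier estimate known to us for
$r\geqslant 4$. The case $r=3$ was settled by the polynomial method of Croot--Lev--Pach
\cite{CLP} and Ellenberg--Gijswijt \cite{EG}. Here the best base known to us is
$3/2^{2/3}=1.8898\dots$, due to Naslund and Sawin \cite{NS}. Our main result,
Theorem \ref{main}, is the inequality
$$
F_r(N)\leqslant 4(N+r)\,\kappa_r^N\qquad\text{for all $r\geqslant 3$ and all $N$.}
$$
It proves the Erd\H{o}s--Szemer\'edi conjecture and improves the base for $r=3$. We do not
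prove the Erd\H{o}s--Rado conjecture.

The natural polynomial detecting $r$-sunflowers has degree $(r-2)N$. Each of the $r$ sets
gets the share $(r-2)N/r$, and for $r\geqslant 4$ this is at least $N/2$, too much for a
nontrivial bound. We get around this with Petrov's form of the method \cite{P}. There one
takes $r$ elements from a subspace $X$ of a group ring with $X^r=0$, and a trivial term of
their product has to be cancelled by a nontrivial one. The $r$ factors need not be supported
on the same family. We fix a member $A$ and let the $j$-th factor use only sets contained in
$A\cup Z_j$, where $Z_1,\dots,Z_r$ are disjoint. Then the sunflower condition holds
automatically outside $A$, and the product has to vanish only in a small quotient of the
group ring.

The other ingredients are also borrowed. Applying a linear dependence in an inclusion matrix
to the traces on one member is the idea of Frankl and Pach \cite{FP}. A random splitting of
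the ground set, followed by a count which remembers $A\cup Z_j$ but forgets $A$, is used in
\cite{ALWZ}. Reducing the problem on all subsets to a problem on sparse uniform families is
standard \cite{ES,DEGKM,ASU}.

\section{Example: three petals}

All families consist of subsets of a finite set $V$. A family is \emph{$k$-uniform} if all its
members have $k$ elements. For $Y\subset V$ we write $\cF[Y]=\{B\in\cF: B\subset Y\}$. We
recognize sunflowers by the following observation.

\medskip
\noindent$(*)$ \textit{If $B_1,\dots,B_r$ have the same size, are not all equal, and every point
belongs to $0$, $1$ or $r$ of them, then they form an $r$-sunflower.}
\medskip

Indeed, all pairwise intersections equal $K=\bigcap B_j$. If two of the sets coincided, they
would equal $K$, and then all the sets would equal $K$, since they have the same size.

The algebraic step is easiest to see in the following statement.

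\textit{Let $\cF$ be $k$-uniform, let $A\in\cF$, and let $Z_1,Z_2,Z_3$ be pairwise disjoint.
Suppose that for $j=1,2,3$ there is a family $\cH_j\subset\cF[A\cup Z_j]$ containing $A$ such
that every set of size at most $k/3$ lies in an even number of members of $\cH_j$. Then $\cF$
contains a $3$-sunflower.}

1) Group ring proof. Consider $\FF_2[C_2^k]$, with the generators $g_a$ of the group indexed
by $a\in A$. Put $\tau_T=\prod_{a\in T}(g_a-1)$, and let $X$ be the span of the $\tau_T$ with
$|T|>k/3$. Since $(g_a-1)^2=0$, we have $X^3=0$. To a set $B$ assign the element
$$
\overline{B}=\prod_{a\in A\cap B}g_a=\sum_{T\subset A\cap B}\tau_T .
$$
By assumption $u_j=\sum_{B\in\cH_j}\overline{B}$ belongs to $X$, so $u_1u_2u_3=0$. Therefore
the number of triples $(B_1,B_2,B_3)\in\cH_1\times\cH_2\times\cH_3$ with
$\overline{B_1}\,\overline{B_2}\,\overline{B_3}=\overline{A}$ is even. One of them is
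$(A,A,A)$, so there is another. It covers each point of $A$ once or three times and each
other point at most once. By $(*)$ it is a sunflower.

2) Polynomial proof. Sum the polynomial $\prod_{a\in A}(x_a+y_a+z_a)$ over the characteristic
vectors $x,y,z$ of the members of $\cH_1,\cH_2,\cH_3$. Every monomial has degree at most $k/3$
in one of $x,y,z$, so the sum is even. The odd summands correspond to the same triples as above.

It remains to show that a large family has a member $A$ for which the $\cH_j$ exist. We do
this next, for any number of petals and over any field.

\section{Linear algebraic lemmata}

Fix a field $\FF$ and integers $0\leqslant t\leqslant k$. For a $k$-uniform family $\cH$ denote
by $\partial_t\cH$ the family of $t$-element sets contained in some member of $\cH$, and put
$$
X_t(\cH)=\Bigl\{f:\cH\to\FF\ \Bigm|\ \sum_{B\in\cH,\ B\supset T}f(B)=0\ \text{ whenever }
|T|\leqslant t\Bigr\}.
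$$
Call a member $A$ \emph{$t$-essential in $\cH$} if $f(A)=0$ for all $f\in X_t(\cH)$.

\begin{lemma}\label{ess}
At most $|\partial_t\cH|$ members are $t$-essential in $\cH$.
\end{lemma}

\begin{proof}
The functions vanishing on all essential members form a subspace containing $X_t(\cH)$. So the
number of essential members is at most the codimension of $X_t(\cH)$. This codimension is the
rank over $\FF$ of the zero-one matrix with entries $[T\subset B]$, where $|T|\leqslant t$ and
$B\in\cH$, and it does not exceed the rank of the same matrix over $\mathbb{Q}$. The identity
$$
\binom{k-|T|}{t-|T|}\,[T\subset B]=\sum_{T'\supset T,\ |T'|=t}[T'\subset B]
$$
shows that over $\mathbb{Q}$ the rows with $|T|=t$ span all rows. Only $|\partial_t\cH|$ of
these are non-zero.
\end{proof}

Call a $k$-uniform family $\cF$ \emph{$(r,t)$-thin} over $\FF$ if, for every $A\in\cF$ and all
pairwise disjoint $Z_1,\dots,Z_r\subset V$, the member $A$ is $t$-essential in at least one of
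the families $\cF[A\cup Z_j]$. The \emph{density} of $\cF$ is $\delta(\cF)=|\cF|/\binom{|V|}{k}$.

\begin{lemma}\label{thin}
Let $\cF$ be $k$-uniform and $(r,t)$-thin over some field, and put $d=k-t$. Then
\begin{equation}\label{shadow}
|\cF|\leqslant r^{d+1}|\partial_t\cF| .
\end{equation}
Moreover, if $z\geqslant 0$ is an integer with $k+rz\leqslant |V|$, then
\begin{equation}\label{density}
\delta(\cF)\leqslant r\binom{k}{d}\Big/\binom{z+d}{d}.
\end{equation}
\end{lemma}

\begin{proof}
Colour the points of $V$ independently and uniformly in $r$ colours, and let $Z_1,\dots,Z_r$ be
the colour classes. Fix $A\in\cF$. By thinness and symmetry, $A$ is $t$-essential in
$\cF[A\cup Z_1]$ with probability at least $1/r$. This event depends only on $Z_1\setminus A$,
so it is independent of the event $A\subset Z_1$, which has probability $r^{-k}$. Hence the
expected number of $t$-essential members of $\cF[Z_1]$ is at least $r^{-k-1}|\cF|$. By
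Lemma \ref{ess} it is at most the expected number of members of $\partial_t\cF$ contained in
$Z_1$, that is, $r^{-t}|\partial_t\cF|$. This gives \eqref{shadow}.

For \eqref{density}, choose uniformly at random a sequence of pairwise disjoint sets
$A,Z_1,\dots,Z_r$ of sizes $k,z,\dots,z$. Let $E_j$ be the event that $A$ belongs to $\cF$ and
is $t$-essential in $\cF[A\cup Z_j]$. By thinness, the union of $E_1,\dots,E_r$ has probability
$\delta(\cF)$. Given $Y=A\cup Z_j$, the set $A$ is uniformly distributed among the $k$-element
subsets of $Y$, and $\cF[Y]$ has at most $\binom{k+z}{t}$ essential members. Thus each $E_j$ has
probability at most
$$
\binom{k+z}{k-d}\Big/\binom{k+z}{k}=\binom kd\Big/\binom{z+d}{d}. \qedhere
$$
\end{proof}

The \emph{link} of $L\subset V$ is the family $\cF_L=\{B\setminus L: L\subset B\in\cF\}$ on the
ground set $V\setminus L$. A sunflower in $\cF_L$ gives a sunflower in $\cF$ with the same petals.

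\begin{lemma}\label{link}
If $\cF$ is $k$-uniform and $0\leqslant n\leqslant k$, then $\delta(\cF_L)\geqslant\delta(\cF)$
for some $L$ of size $k-n$.
\end{lemma}

\begin{proof}
The union of a random $(k-n)$-element set $L$ and a random $n$-element subset of $V\setminus L$
is a uniformly random $k$-element set. So $\delta(\cF)$ is the average of the $\delta(\cF_L)$.
\end{proof}

\section{Vanishing products}

Now we work in the group ring $\mathbb{Q}[\mathbb{Z}^V]$ of Laurent polynomials in the variables
$g_v$, $v\in V$. Write $g^\alpha=\prod g_v^{\alpha_v}$ for $\alpha\in\mathbb{Z}^V$, and identify
sets with their characteristic vectors. The elements $\tau_v=g_v-1$ generate the augmentation
ideal $I$. For a function $f$ on a family $\cH$ we have
$$
\widehat f:=\sum_{B\in\cH}f(B)g^B=\sum_{T\subset V}\Bigl(\sum_{B\in\cH,\ B\supset T}f(B)\Bigr)
\prod_{v\in T}\tau_v .
$$
In particular, $f\in X_t(\cH)$ implies $\widehat f\in I^{t+1}$.

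\begin{theorem}\label{alg}
Let $r\geqslant 3$, and let $\cF$ be a $k$-uniform family without $r$-sunflowers. If
$0\leqslant t\leqslant k$ and $r(t+1)>(r-2)k$, then $\cF$ is $(r,t)$-thin over $\mathbb{Q}$.
In particular,
$$
|\cF|\leqslant r^{\lceil 2k/r\rceil+1}\,\bigl|\partial_{\lfloor (r-2)k/r\rfloor}\cF\bigr| .
$$
\end{theorem}

\begin{proof}
Assume that $\cF$ is not thin. Then there are $A\in\cF$, pairwise disjoint sets $Z_1,\dots,Z_r$
and functions $f_j\in X_t(\cF[A\cup Z_j])$ with $f_j(A)\ne0$ for all $j$.

Let $J$ be the ideal generated by the elements $\tau_v$ for $v\notin A$ and $\tau_a^{r-1}$ for
$a\in A$. By the pigeonhole principle every product of more than $(r-2)k$ elements $\tau_v$
lies in $J$. Therefore
$$
\widehat f_1\cdots\widehat f_r\in I^{r(t+1)}\subset J .
$$
Define a linear functional $\Lambda$ on the group ring by
$$
\Lambda(g^\alpha)=P(\alpha):=\prod_{a\in A}\ \prod_{i=2}^{r-1}(\alpha_a-i).
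$$
The number $\Lambda(g^\alpha\tau_v^m)$ is the $m$-th finite difference of $P$ in the variable
$\alpha_v$, taken at $\alpha$. The polynomial $P$ does not depend on $\alpha_v$ for $v\notin A$
and has degree $r-2$ in each of the other variables. So $\Lambda$ vanishes on $J$, and
$$
0=\Lambda(\widehat f_1\cdots\widehat f_r)=
\sum_{B_j\in\cF[A\cup Z_j]}f_1(B_1)\cdots f_r(B_r)\,P(B_1+\dots+B_r).
$$
The summand with $B_1=\dots=B_r=A$ equals $((r-2)!)^k f_1(A)\cdots f_r(A)\ne0$. Hence some other
tuple $(B_1,\dots,B_r)$ also gives a non-zero summand.

These sets are not all equal, because $A$ is the only $k$-element subset of
$(A\cup Z_1)\cap(A\cup Z_2)=A$. Each point of $A$ belongs to $0$, $1$ or $r$ of them, because
$P(B_1+\dots+B_r)\neq 0$. Each point outside $A$ belongs to at most one of them, because the
$Z_j$ are disjoint. By $(*)$ they form an $r$-sunflower, a contradiction.

The last claim is \eqref{shadow} for $t=\lfloor(r-2)k/r\rfloor$.
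\end{proof}

\begin{remark}
If $r-1$ is a power of a prime $p$, then over $\FF_p$ the quotient by $J$ is the group algebra
$\FF_p[C_{r-1}^k]$. The inclusion $I^{r(t+1)}\subset J$ then becomes the relation $X^r=0$ for a
power $X$ of its augmentation ideal, as in \cite{P} and in our example.
\end{remark}

\section{Frankl--Wilson refinement}

The Frankl--Wilson theorem \cite{FW} finds two sets with a prescribed intersection size. An
additional factor in the polynomial gives an analogue for sunflowers.

\begin{theorem}\label{fw}
Let $q$ be a power of a prime $p$, let $r\geqslant3$ and $2q-1\leqslant k\leqslant N=|V|$.
Suppose that a $k$-uniform family $\cF$ has no $r$-sunflower with petals of size exactly $q$.
Then
$$
\delta(\cF)\leqslant r\left(\frac{2qr}{N-k+1}\right)^{\lceil 2q/r\rceil}.
$$
\end{theorem}

\begin{proof}
Passing to a link does not change $N-k$, so by Lemma \ref{link} we may assume that $k=2q-1$.
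Put $d=\lceil 2q/r\rceil$ and $t=k-d\geqslant0$. We claim that $\cF$ is $(r,t)$-thin over $\FF_p$.

Otherwise take $A$, $Z_j$ and $f_j$ as in the proof of Theorem \ref{alg}, now over $\FF_p$. For
sets $B_1,\dots,B_r$ let $n_a$ be the number of those containing $a$, and put
$$
Q(B_1,\dots,B_r)=\binom{|A\cap B_1\cap B_2|}{q-1}\prod_{a\in A}\binom{n_a-2}{r-2}.
$$
This is an integer-valued polynomial in the zero-one variables $[a\in B_j]$. Its degree is at
most $2(q-1)+(r-2)k=(r-1)k-1$, which is less than $r(t+1)$ because $r(d-1)<k+1$. The multilinear
form of $Q$ has integer coefficients, by M\"obius inversion, and each of its monomials has degree
at most $t$ in the variables of some $B_j$. Therefore
$$
\sum_{B_j\in\cF[A\cup Z_j]}f_1(B_1)\cdots f_r(B_r)\,Q(B_1,\dots,B_r)=0\quad\text{in }\FF_p .
$$
By Lucas' theorem, $\binom{m}{q-1}$ is non-zero modulo $p$ exactly when $m\equiv q-1\pmod q$. So
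$Q(A,\dots,A)=\binom{2q-1}{q-1}$ is non-zero in $\FF_p$, and $Q$ is non-zero at some other tuple.
Since $\binom{n_a-2}{r-2}=0$ for $2\leqslant n_a\leqslant r-1$, this tuple is an $r$-sunflower, as
before. Its kernel $B_1\cap B_2\subset A$ has size less than $2q-1$ and congruent to $q-1$ modulo
$q$. Thus the petals have size $q$, a contradiction.

Now apply \eqref{density} with $z=\lfloor(N-k)/r\rfloor$. We get
$\delta(\cF)\leqslant r\,(k/(z+1))^d$, and $z+1\geqslant(N-k+1)/r$.
\end{proof}

\section{Subsets of a finite set}

The constant $\beta_r$ enters through the estimate
\begin{equation}\label{beta}
\binom nd\leqslant\beta_r^{\,d}\qquad\text{for }n\leqslant rd/2 .
\end{equation}
It follows from $\binom nd x^d\leqslant(1+x)^{rd/2}$ with $x=2/(r-2)$.

\begin{theorem}\label{main}
For all $r\geqslant3$ and $N\geqslant1$ we have $F_r(N)\leqslant4(N+r)\,\kappa_r^N$.
\end{theorem}

\begin{proof}
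Let $\cF$ be a family of subsets of an $N$-element set without $r$-sunflowers, and let
$\cF^{(k)}$ consist of its $k$-element members. Write $\beta=\beta_r$ and $\theta=\kappa_r-1$,
so that $\theta^r=1-1/\beta>1/2$.

Fix $k$ with $N/4\leqslant k\leqslant N$ and put
$$
z=\left\lfloor\frac{N-k}r\right\rfloor,\qquad d=\left\lfloor\frac z{\beta-1}\right\rfloor,\qquad
n=\left\lfloor\frac{rd}2\right\rfloor .
$$
Since $\beta-1>3/2$, we have $d\leqslant z$ and $d\leqslant n\leqslant(N-k)/3\leqslant k$. By
Lemma \ref{link}, some $n$-uniform link of $\cF^{(k)}$ has density at least $\delta(\cF^{(k)})$.
This link has no $r$-sunflowers, and its ground set has $N-k+n\geqslant n+rz$ points. Further,
$2n\geqslant rd-1>r(d-1)$, which is equivalent to $r(n-d+1)>(r-2)n$. By Theorem \ref{alg} the
link is $(r,n-d)$-thin. So \eqref{density} and \eqref{beta} give
$$
\delta(\cF^{(k)})\leqslant r\beta^{d}\Big/\binom{z+d}d .
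$$
The choice of $d$ implies
$$
\frac{z+d+1}\beta-1\leqslant d\leqslant\frac{z+d+1}\beta ,
$$
so $d$ is a most probable number of successes in $z+d$ independent trials with success
probability $1/\beta$. Consequently
$$
\binom{z+d}d\beta^{-d}\,\theta^{rz}\geqslant\frac1{z+d+1}.
$$
Using $r(z+d+1)\leqslant2N+r$ and $\theta^{rz}\leqslant\theta^{N-k-r}<2\theta^{N-k}$, we obtain
$$
|\cF^{(k)}|\leqslant(4N+2r)\binom Nk\theta^{N-k}.
$$
The sum of these bounds over $k\geqslant N/4$ is at most $(4N+2r)(1+\theta)^N=(4N+2r)\kappa_r^N$.
The number of sets of size less than $N/4$ is at most
$$
\sum_{k=0}^N\binom Nk3^{N/4-k}=\left(\frac4{3^{3/4}}\right)^N<1.76^N<\kappa_r^N .
$$
Adding the two bounds finishes the proof.
\end{proof}

A polynomial dependence on $r$ is unavoidable, by a standard product construction (compare
\cite{DEGKM}). The $(r-2)$-element subsets of a $(2r-4)$-element set contain no $r$-sunflower,
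because its union would have at least $2r-3$ points. By $(*)$, a direct product of uniform
families without $r$-sunflowers on disjoint ground sets again has none. So
$F_r(N)\geqslant\binom{2r-4}{r-2}^{\lfloor N/(2r-4)\rfloor}$, and for an absolute constant $C$
$$
\frac2{er^2}<2-\limsup_{N\to\infty}F_r(N)^{1/N}\leqslant\frac{C\log r}r .
$$

Erd\H{o}s \cite{E} asked how large the sum of reciprocals of a set of integers can be if no $r$
of them have equal pairwise least common multiples. Tang and Zhang \cite{TZ} showed that a
saving of a power of the logarithm in this problem is equivalent to the Erd\H{o}s--Szemer\'edi
conjecture. We include the short deduction for completeness.

\begin{corollary}
Fix $r\geqslant3$. If $S\subset\{1,\dots,x\}$ contains no $r$ distinct numbers with equal pairwise
least common multiples, then $\sum_{a\in S}1/a\leqslant(\log x)^{\kappa_r-1+o(1)}$.
\end{corollary}

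\begin{proof}
Fix $\lambda>\kappa_r$, and let $\nu(m)$ be the number of prime divisors of $m$. Consider the
representations $m=ab$ with $a\in S$ and $b$ squarefree. For two of them we have
$\mathrm{lcm}(a,a')=m/\gcd(b,b')$, so the sets of prime divisors of the numbers $b$ contain no
$r$-sunflower. By Theorem \ref{main} there are $O(\lambda^{\nu(m)})$ representations. Hence
$$
\sum_{a\in S}\frac1a\sum_{\substack{b\leqslant x\\ b\text{ squarefree}}}\frac1b
\ll\sum_{m\leqslant x^2}\frac{\lambda^{\nu(m)}}m
\leqslant\prod_{p\leqslant x^2}\left(1+\frac\lambda{p-1}\right)\ll(\log x)^\lambda ,
$$
while the sum over $b$ has order $\log x$.
\end{proof}

\section{Words over a large alphabet}

Following Alon, Shpilka and Umans \cite{ASU}, say that $r$ distinct words in $\{1,\dots,D\}^n$
form an $r$-sunflower if in each position their letters are all equal or all different. For
$r=3$, Naslund and Sawin \cite{NS} bounded the sets without such triples by
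$\bigl(3\cdot2^{-2/3}(D-1)^{2/3}\bigr)^n$. The next theorem replaces the exponent $2/3$ by $1/3$
and gives a power saving for every $r$.

\begin{theorem}\label{words}
Let $r\geqslant3$. A set $W\subset\{1,\dots,D\}^n$ without $r$-sunflowers has at most
$(4D^{1-2/r})^n$ elements.
\end{theorem}

\begin{proof}
Let $m$ be a multiple of $r$, and put $k=mn$, $d=2k/r$, $t=k-d$. The set of concatenations
$W^m\subset\{1,\dots,D\}^k$ has no $r$-sunflowers, since a sunflower restricts on each block to
a sunflower or to $r$ equal words. Identify a word $w$ with the set $\{(i,w_i):1\leqslant
i\leqslant k\}$. We get a $k$-uniform family $\cF$ without $r$-sunflowers, and
$|\partial_t\cF|\leqslant\binom kdD^t$. By Theorem \ref{alg} and \eqref{beta},
$$
|W|^m\leqslant r\,(r\beta_r)^dD^t .
$$
We have $r\beta_r\leqslant2^r$. For $r=3,4,5$ the left side is $7.79\dots$, $16$ and $26.89\dots$,
and for $r\geqslant6$ it is less than $er^2/2<2^r$. Thus $|W|^m\leqslant r\,4^kD^{(1-2/r)k}$.
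Take $m$-th roots and let $m$ tend to infinity.
\end{proof}

The Erd\H{o}s--Rado conjecture would give a bound independent of $D$, and the proof above does
not reach this. The following intermediate statement is a consequence of that conjecture, and it
would replace $1-2/r$ by an arbitrarily small exponent.

\begin{conjecture}
For all $r\geqslant3$ and $0<\varepsilon<1$ there is $C$ such that every $k$-uniform family $\cF$
without $r$-sunflowers satisfies $|\cF|\leqslant C^k|\partial_{\lfloor\varepsilon k\rfloor}\cF|$.
\end{conjecture}

Theorem \ref{alg} proves it for $\varepsilon\geqslant1-2/r$.

\end{document}
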